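\documentclass{amsart}

\usepackage{amsfonts, amssymb, amsmath, amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\numberwithin{equation}{section}
\begin{document}

\title{On affine Fourier restriction to smooth convex hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Fourier extension operator for affine surface measure on a smooth convex hypersurface maps $L^2$ to $L^q$ for every $q$ above the Stein--Tomas exponent. The result holds in all dimensions and needs no finite type condition. Its main ingredient is an affine invariant Bernstein inequality near the boundary of a convex semialgebraic set.
\end{abstract}

\maketitle \thispagestyle{empty}

\section{Introduction}

Let $S$ be a compact subset of a smooth hypersurface in $\mathbb{R}^{d+1}$, $d \geq 1$, with surface measure $\sigma$ and Gaussian curvature $\kappa$, and let $\mathrm{d}\mu_\alpha = |\kappa|^\alpha \, \mathrm{d}\sigma$. If $\kappa$ never vanishes, the theorem of Stein and Tomas \cite{Stein}, \cite{Tomas} gives the extension estimate\footnote{The notation $X \lesssim Y$ means $X \leq CY$, where $C$ may depend on the hypersurface and on the fixed exponents, including the small ones $\epsilon$ and $\eta$. Fourier transforms are taken with the kernel $e^{-2\pi i x \cdot \xi}$.}
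\begin{equation} \label{e:extension}
\|\widehat{f \,\mathrm{d}\mu_\alpha}\|_{L^q(\mathbb{R}^{d+1})} \lesssim \|f\|_{L^2(\mu_\alpha)}
\end{equation}
for $q \geq \frac{2(d+2)}{d}$. When $\kappa$ is allowed to vanish, one relies on the weight to compensate, and the natural choice is the affine surface measure, for which $\alpha = \frac{1}{d+2}$. It is a long-standing problem to decide whether this measure restores the Stein--Tomas range on convex hypersurfaces.

For $d=1$ it does, by a theorem of Sj\"olin \cite{Sjolin}. The problem in higher dimensions was studied by Carbery and Ziesler \cite{CZ}. Results for surfaces of revolution, and for certain exponents under a multiplicity hypothesis, may be found in \cite{CKZ} and \cite{Oberlin}. For $d=2$, Li \cite{Li} treated general smooth surfaces, up to the endpoint, by means of the decoupling theory of Li and Yang \cite{LiYang}; see also \cite{GMO}. Another approach is through the decay of damped oscillatory integrals, as in \cite{SoggeStein} and \cite{CDMM}, which in general requires a much larger value of $\alpha$. For convex analytic hypersurfaces of finite type, Lee and Oh \cite{LeeOh} proved the optimal decay of $\widehat{\mathrm{d}\mu_{1/2}}$ when $d = 2,3$, and with a logarithmic loss when $d=4$. For $d=2,3$ this gives the affine estimate including the endpoint. Such decay can fail when $d \geq 5$ (see \cite{CDMM}), and to our knowledge the problem has remained open in these dimensions even for analytic hypersurfaces.

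We call $S$ a \emph{smooth convex hypersurface} if the ambient hypersurface is $C^\infty$ and its second fundamental form is positive semidefinite for a continuous choice of unit normal. The curvature may vanish to infinite order, and on a set of positive measure.

\begin{theorem} \label{t:main}
Let $S \subset \mathbb{R}^{d+1}$ be a smooth convex hypersurface, where $d \geq 1$. Then \eqref{e:extension} holds whenever
\begin{equation} \label{e:range}
q \geq \frac{2(d+2)}{d}, \qquad \alpha > \frac{2}{dq}.
\end{equation}
In particular, it holds for affine surface measure for all $q > \frac{2(d+2)}{d}$.
\end{theorem}

Knapp's example shows that the first condition in \eqref{e:range} is necessary as soon as $S$ contains an open piece on which $\kappa \neq 0$. On the graph of $|\xi|^{2m}$, testing \eqref{e:extension} on the caps $|\xi| \leq r$ gives
\begin{equation*}
d + (2m-2)d\alpha \geq \frac{2(d+2m)}{q},
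\end{equation*}
which is false for large $m$ if $\alpha < \frac{2}{dq}$. Thus Theorem \ref{t:main} is sharp apart from the borderline $\alpha = \frac{2}{dq}$. We do not treat this borderline, which contains the affine estimate at $q = \frac{2(d+2)}{d}$.

Theorem \ref{t:main} will follow from an inequality in which no curvature appears. Let $\mathcal{K}_M(n)$ be the class of closed convex sets $K \subset \mathbb{R}^n$ whose boundary lies in the zero set of a nonzero real polynomial of degree at most $M$. This class is affine invariant. For $z \in K$ let
\begin{equation*}
v_K(z) = |\{ w \in \mathbb{R}^n : z + w \in K, \ z - w \in K\}|
\end{equation*}
be the volume of the Macbeath region \cite{Macbeath} of $K$ at $z$. A \emph{convex body} is a compact convex set with nonempty interior.

\begin{theorem} \label{t:bernstein}
Let $N \geq 2$, $q = \frac{2(N+1)}{N-1}$ and $0 < \epsilon < \frac{2}{N+1}$. Suppose that $K \in \mathcal{K}_M(N)$, that $B \subset \mathbb{R}^N$ is a convex body, and that $V > 0$. If $u \in L^2(\mathbb{R}^N)$ and $\widehat{u}$ vanishes outside $\{z \in K \cap B : v_K(z) \leq V\}$, then
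\begin{equation} \label{e:bernstein}
\|u\|_{L^q}^2 \leq C |B|^\epsilon V^{\frac{2}{N+1} - \epsilon} \|u\|_{L^2}^2,
\end{equation}
where $C$ depends only on $N$, $M$ and $\epsilon$.
\end{theorem}

Apart from the factor $(|B|/V)^\epsilon$, this is the bound that Bernstein's inequality gives for a single box of volume $V$. We derive it from the decoupling theorem of Bourgain and Demeter \cite{BD}. We do not construct a canonical family of flat boxes. Convex pieces of any shape are allowed, and this freedom lets us deal with all degenerations of $K$ by compactness.

Section \ref{s:main} deduces Theorem \ref{t:main} from Theorem \ref{t:bernstein}, and Section \ref{s:bernstein} proves the latter. Throughout, $P_A$ denotes the Fourier multiplier with symbol $\mathbf{1}_A$, and $\mathcal{F}(A)$ is the space of $u \in L^2$ with $P_A u = u$.

\section{Proof of Theorem \ref{t:main}} \label{s:main}

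After localising and rotating, we may suppose that $S$ is the graph of $\phi$ over a closed ball $D \subset \mathbb{R}^d$, where $\phi$ is smooth and convex near the concentric ball $2D$. Surface measure is comparable to $\mathrm{d}\xi$, and the curvature is comparable to $\det \phi''$, so from now on we write $\kappa = \det \phi''$. Set $q_0 = \frac{2(d+2)}{d}$ and
\begin{equation*}
Ef(x,t) = \int_{2D} e^{2\pi i (x \cdot \xi + t \phi(\xi))} f(\xi) \, \mathrm{d}\xi.
\end{equation*}
We claim that, for every $\eta > 0$,
\begin{equation} \label{e:dyadic}
\|Ef\|_{L^{q_0}}^2 \lesssim \lambda^{-\frac{1}{d+2} - \eta} \|f\|_{L^2}^2
\end{equation}
whenever $0 < \lambda \leq 1$ and $f$ vanishes outside $\{\xi \in D : \kappa(\xi) \geq \lambda\}$. Since $\|Ef\|_{L^\infty} \lesssim \|f\|_{L^2}$, H\"older's inequality then gives $\|Ef\|_{L^q}^2 \lesssim \lambda^{-\frac{2}{dq} - \eta}\|f\|_{L^2}^2$ for $q \geq q_0$. Splitting a general $f \in L^2(D)$ according to the dyadic size of $\kappa$, we get
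\begin{equation*}
\|E(\kappa^{\alpha/2} f)\|_{L^q} \lesssim \sum_{j \geq 0} 2^{-\frac{j}{2}(\alpha - \frac{2}{dq} - \eta)} \|f\|_{L^2}.
\end{equation*}
Under \eqref{e:range} the series converges for small $\eta$, and \eqref{e:extension} follows.

It suffices to prove \eqref{e:dyadic} for small $\lambda$. Let $\chi = \chi_0 \, \chi_1(\kappa/\lambda)$, where $\chi_0$ and $\chi_1$ are smooth with values in $[0,1]$, the function $\chi_0$ equals $1$ on $D$ and is supported in $\frac{3}{2}D$, and $\chi_1$ equals $0$ on $(-\infty,\frac{1}{2}]$ and $1$ on $[1,\infty)$. Derivatives of $\chi$ of order $j$ are $O(\lambda^{-j})$, and $\kappa \geq \lambda/2$ on the support $\Sigma$ of $\chi$. Put
\begin{equation*}
R = \lambda^{-80}, \qquad \Omega = \{(\xi,\tau) : \xi \in \Sigma, \ |\tau - \phi(\xi)| \leq R^{-1}\}.
\end{equation*}
We shall use two estimates, proved below. The first is
\begin{equation} \label{e:dispersive}
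|E\chi(x,t)| \lesssim \lambda^{-1/2} |t|^{-d/2} \qquad \text{for } |t| \geq R^{1/2},
\end{equation}
and the second is that, for every $\eta > 0$,
\begin{equation} \label{e:layer}
\|u\|_{L^{q_0}}^2 \lesssim R^{-1+\eta} \lambda^{-\frac{1}{d+2}} \|u\|_{L^2}^2 \qquad \text{for } u \in \mathcal{F}(\Omega).
\end{equation}

Let $W(t)$ be the Fourier multiplier on $\mathbb{R}^d$ with symbol $\chi e^{2\pi i t \phi}$. For a Schwartz function $g$ on $\mathbb{R}^{d+1}$ we have
\begin{equation*}
\int \chi \, |E^*g|^2 \, \mathrm{d}\xi = \iint \langle W(t-t') g(\cdot,t'), g(\cdot,t) \rangle \, \mathrm{d}t' \mathrm{d}t.
\end{equation*}
Choose a Schwartz function $\beta$ on $\mathbb{R}$ such that $\beta(0) = 1$ and $\widehat{\beta}$ is supported in $[-1,1]$. Write the right-hand side as $I_0 + I_1$ by inserting the factors $\beta(\frac{t-t'}{R})$ and $1 - \beta(\frac{t-t'}{R})$.

The form $I_0$ is given by the space-time multiplier $\chi(\xi) R \widehat{\beta}(R(\tau - \phi(\xi)))$, which is $O(R)$ and is supported in $\Omega$. By the dual form of \eqref{e:layer},
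\begin{equation*}
|I_0| \lesssim R \|P_\Omega g\|_{L^2}^2 \lesssim R^\eta \lambda^{-\frac{1}{d+2}} \|g\|_{L^{q_0'}}^2.
\end{equation*}
For $I_1$, note that $W(t)$ is a contraction on $L^2$ with convolution kernel $E\chi(\cdot,t)$. Interpolation gives
\begin{equation*}
|1 - \beta(t/R)| \, \|W(t)\|_{L^{q_0'} \to L^{q_0}} \lesssim \min\{1,|t|/R\} \, \|E\chi(\cdot,t)\|_{L^\infty}^{\frac{2}{d+2}} \lesssim \lambda^{-\frac{1}{d+2}} |t|^{-\frac{d}{d+2}}.
\end{equation*}
Here we used \eqref{e:dispersive} when $|t| \geq R^{1/2}$, and the bounds $|E\chi| \lesssim 1$ and $|t|/R \leq R^{-1/2}$ otherwise. As $\frac{d}{d+2} = \frac{2}{q_0}$, the Hardy--Littlewood--Sobolev inequality in $t$ yields $|I_1| \lesssim \lambda^{-\frac{1}{d+2}} \|g\|_{L^{q_0'}}^2$. Since $\eta$ is arbitrary and $\chi = 1$ wherever $f \neq 0$, we obtain \eqref{e:dyadic} by duality.

\begin{proof}[Proof of \eqref{e:dispersive}]
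The eigenvalues of $\phi''$ are $O(1)$, so the smallest is $\gtrsim \lambda$ on $\Sigma$, and hence also within a distance $c\lambda$ of $\Sigma$ for some fixed $c > 0$. Elsewhere $\phi'' \geq 0$. Integrating along the segment between $\xi, \xi' \in \Sigma$ gives
\begin{equation*}
|\nabla \phi(\xi) - \nabla \phi(\xi')| \gtrsim \lambda \min\{\lambda, |\xi - \xi'|\} \gtrsim \lambda^2 |\xi - \xi'|.
\end{equation*}
Let $\Phi(\xi) = \phi(\xi) + x \cdot \xi/t$, and let $\xi_0$ minimise $|\nabla \Phi|$ on $\Sigma$. For $\xi \in \Sigma$ we then have
\begin{equation*}
|\nabla \Phi(\xi)| \geq \tfrac{1}{2} |\nabla \Phi(\xi) - \nabla \Phi(\xi_0)| \gtrsim \lambda^2 |\xi - \xi_0|.
\end{equation*}
Put $r = |t|^{-2/5}$, so that $r \leq \lambda$, and split the integral $E\chi(x,t)$ using a smooth cutoff at scale $r$ centred at $\xi_0$.

In the outer part $|\nabla \Phi| \gtrsim \lambda^2 r$, and the derivatives of $\Phi$ of order at least two are $O(1)$. Thus derivatives of order $j$ of the amplitude are $O(r^{-j})$, and those of $\nabla \Phi/|\nabla \Phi|^2$ are $O((\lambda^2 r)^{-1-j})$. Each integration by parts therefore gains a factor $(|t| \lambda^4 r^2)^{-1}$, which is at most $|t|^{-1/10}$ because $|t| \geq \lambda^{-40}$. After $5d$ such steps we see that this part is $O(|t|^{-d/2})$.

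In the inner part we substitute $\xi = \xi_0 + r\zeta$ and expand $\Phi$ to second order. Since $|t| r^3 \leq 1$, the remainder can be absorbed into the amplitude. Up to a unimodular factor we obtain
\begin{equation*}
r^d \int e^{\pi i t r^2 \phi''(\xi_0) \zeta \cdot \zeta + 2\pi i b \cdot \zeta} a(\zeta) \, \mathrm{d}\zeta,
\end{equation*}
where $b \in \mathbb{R}^d$ and $a$ lies in a bounded subset of $C_c^\infty$. By the formula for the Fourier transform of an imaginary Gaussian, this is at most $r^d |\det(t r^2 \phi''(\xi_0))|^{-1/2} \|\widehat{a}\|_{L^1} \lesssim \lambda^{-1/2}|t|^{-d/2}$.
\end{proof}

\begin{proof}[Proof of \eqref{e:layer}]
As in \cite{LiYang}, we first pass to polynomials. Fix $0 < \epsilon < \frac{2}{d+2}$ with $(1 + \frac{3d}{2})\epsilon \leq \eta$. Cover $\Sigma$ by $O(R^{d\epsilon})$ nonoverlapping closed cubes $Q \subset 2D$ of side $R^{-\epsilon}$, and let $\Omega_Q$ be the part of $\Omega$ above $Q$. Let $\phi_Q$ be the Taylor polynomial of $\phi$ of degree $m$ at the centre $\xi_Q$ of $Q$. If $m = m(\epsilon) \geq 2$ is large and $\lambda$ is small, then $|\phi - \phi_Q| \leq R^{-2}$ and $\|\phi'' - \phi_Q''\| \leq R^{-2}$ on $Q$. Hence $\psi = \phi_Q + R^{-2}|\xi - \xi_Q|^2$ satisfies
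\begin{equation*}
\psi'' \geq \phi'' \geq 0, \qquad |\psi - \phi| \leq R^{-1}
\end{equation*}
on $Q$. It follows that
\begin{equation*}
K = \{(\xi,\tau) : \xi \in Q, \ \tau \geq \psi(\xi) - 2R^{-1}\}
\end{equation*}
belongs to $\mathcal{K}_{m+2d}(d+1)$ and contains $\Omega_Q$.

Let $(\xi,\tau) \in \Omega_Q$, so that $\tau \leq \psi(\xi) + 2R^{-1}$, and suppose that both points $(\xi,\tau) \pm (\zeta,\rho)$ lie in $K$. Then
\begin{equation*}
\psi(\xi + \zeta) - 2R^{-1} - \tau \leq \rho \leq \tau - \psi(\xi - \zeta) + 2R^{-1}.
\end{equation*}
The polynomial $p(r) = \psi(\xi + r\zeta) + \psi(\xi - r\zeta) - 2\psi(\xi)$ is even and convex on $[-1,1]$, with $p(0) = 0$. The interval above has length at most $8R^{-1} - p(1)$. So $\rho$ lies in an interval of length at most $8R^{-1}$ determined by $\zeta$, and $0 \leq p \leq 8R^{-1}$ on $[-1,1]$. Since $p$ has degree at most $m$, we deduce that
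\begin{equation*}
2\psi''(\xi) \zeta \cdot \zeta = p''(0) \lesssim R^{-1}.
\end{equation*}
Moreover $\det \psi''(\xi) \geq \kappa(\xi) \geq \lambda/2$, so $\zeta$ lies in an ellipsoid of volume $O(R^{-d/2}\lambda^{-1/2})$. Consequently $v_K \leq V$ on $\Omega_Q$, where $V$ is a constant multiple of $R^{-1-d/2}\lambda^{-1/2}$.

We apply Theorem \ref{t:bernstein} with $N = d+1$ and $B$ a fixed ball containing $\Omega$. Summing over $Q$ by the Cauchy--Schwarz inequality gives
\begin{equation*}
\|u\|_{L^{q_0}}^2 \lesssim R^{d\epsilon} \sum_Q \|P_{\Omega_Q} u\|_{L^{q_0}}^2 \lesssim R^{d\epsilon} V^{\frac{2}{d+2} - \epsilon} \|u\|_{L^2}^2 \lesssim R^{-1 + (1 + \frac{3d}{2})\epsilon} \lambda^{-\frac{1}{d+2}} \|u\|_{L^2}^2. \qedhere
\end{equation*}
\end{proof}

\begin{remark}
For given $(q,\alpha)$ satisfying \eqref{e:range}, the argument involves only finitely many derivatives of $\phi$. The constant is therefore uniform over families of convex functions that are bounded in $C^k(2D)$, for some $k = k(d,q,\alpha)$.
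\end{remark}

\section{A compactness approach to the Bernstein inequality} \label{s:bernstein}

Fix $N$, $M$, $q$ and $\epsilon$ as in Theorem \ref{t:bernstein}. We work in $\mathbb{R}^n$ for $1 \leq n \leq N$, always with this value of $q$, and write $\mathbb{B}$ for the closed unit ball.

Let $U \subset \mathbb{R}^n$ be a bounded Borel set. A \emph{decomposition of $U$ with constant $c$} is a finite partition of $U$ into Borel sets $A_j$, together with convex bodies $B_j \supset A_j$, such that
\begin{equation} \label{e:decomposition}
\|u\|_{L^q}^2 \leq c \sum_j |B_j|^{-\epsilon} \|P_{A_j} u\|_{L^q}^2 \qquad \text{for all } u \in \mathcal{F}(U).
\end{equation}
Let $\gamma(U)$ be the infimum of all such constants. For a compact set $Z$, let $\overline{\gamma}(Z)$ be the infimum of $\gamma(U)$ over bounded open sets $U \supset Z$. We say that $Z$ is \emph{negligible} if $\overline{\gamma}(Z) = 0$.

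Both $\gamma$ and $\overline{\gamma}$ are monotone, and an invertible affine map multiplies them by the $\epsilon$-th power of the modulus of its determinant. Decompositions with one piece show that
\begin{equation} \label{e:trivial}
\overline{\gamma}(Z) \leq |B|^\epsilon \qquad \text{if } Z \subset B \text{ and } B \text{ is compact and convex}.
\end{equation}
In particular, compact subsets of hyperplanes are negligible. The triangle and Cauchy--Schwarz inequalities give
\begin{equation} \label{e:union}
\gamma(U_1 \cup \cdots \cup U_k) \leq k \max_i \gamma(U_i),
\end{equation}
so finite unions of negligible sets are negligible. If $I$ is a bounded interval, then applying \eqref{e:decomposition} for each value of the last variable and using Minkowski's inequality in $L^{q/2}$ gives
\begin{equation} \label{e:cylinder}
\gamma(U \times I) \leq |I|^\epsilon \gamma(U).
\end{equation}
Finally, if an open set $U$ containing the compact set $Z$ has a decomposition \eqref{e:decomposition}, then
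\begin{equation} \label{e:compose}
\overline{\gamma}(Z) \leq c \max_j |B_j|^{-\epsilon} \, \overline{\gamma}(Z \cap B_j).
\end{equation}
To see this, take bounded open sets $U_j \supset Z \cap B_j$. The set $U' = U \setminus \bigcup_j (B_j \setminus U_j)$ is open and contains $Z$, and $U' \cap A_j \subset U_j$. Following \eqref{e:decomposition} by decompositions of the sets $U_j$, we find that $\gamma(U') \leq c \max_j |B_j|^{-\epsilon} \gamma(U_j)$.

We need the following form of the Bourgain--Demeter theorem (see \cite[Theorem 1.1]{BD} and the subcritical estimate stated after it). Let $n \geq 2$, and let $h$ be smooth with positive definite Hessian near a closed cube $Q \subset \mathbb{R}^{n-1}$. For small $\delta > 0$, partition $U_\delta = \{(\xi,\tau) : \xi \in Q, \ |\tau - h(\xi)| < \delta\}$ into the sets $\theta$ lying above a grid of cubes of side comparable to $\delta^{1/2}$. Then, for $2 \leq q \leq \frac{2(n+1)}{n-1}$ and $\epsilon > 0$,
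\begin{equation*}
\|u\|_{L^q}^2 \lesssim \delta^{-\epsilon} \sum_\theta \|P_\theta u\|_{L^q}^2 \qquad \text{for all } u \in \mathcal{F}(U_\delta).
\end{equation*}
Our $q$ is in this range because $n \leq N$. Each $\theta$ lies in a convex body of volume $O(\delta^{(n+1)/2})$, so $\gamma(U_\delta) \lesssim \delta^{\epsilon(n-1)/2}$. Hence
\begin{equation} \label{e:curved}
\text{the graph of $h$ over any compact subset of the interior of $Q$ is negligible.}
\end{equation}

The heart of the matter is that the same is true of boundaries which are neither smooth nor curved.

\begin{proposition} \label{p:negligible}
If $1 \leq n \leq N$ and $K \in \mathcal{K}_M(n)$, then every compact subset of $\partial K$ is negligible.
\end{proposition}

Uniformity in $K$ will come from the next lemma.

\begin{lemma} \label{l:compact}
Let $K_j \in \mathcal{K}_M(n)$ be a sequence with $\partial K_j \cap \mathbb{B} \neq \emptyset$. After passing to a subsequence, there is $K \in \mathcal{K}_M(n)$ with the following properties.
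\begin{enumerate}
\item If $U$ is an open set containing $\partial K \cap \mathbb{B}$, there is $\delta > 0$ such that $U$ contains the $\delta$-neighbourhood of $\partial K_j \cap \mathbb{B}$ for all large $j$.
\item If the sets $K_j$ contain segments with midpoints in $\mathbb{B}$ and lengths tending to infinity, then $K$ contains a line.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Arzel\`a--Ascoli theorem, we may assume that the functions $\operatorname{dist}(\cdot,K_j)$ converge locally uniformly. The limit is $\operatorname{dist}(\cdot,K)$, where $K$ is the closed convex set of all limits of sequences $z_j \in K_j$. Property (2) follows by taking a subsequence along which the midpoints and the directions converge.

If points $z_j \in \partial K_j$ converge to $z$ along a subsequence, then a limit of supporting half-spaces at $z_j$ supports $K$ at $z$. So $z \in \partial K$, and this gives (1). Conversely, let $z \in \partial K$. There are points $z_j \in K_j$ tending to $z$, and there are points $w \notin K$ arbitrarily near $z$. For large $j$ we have $w \notin K_j$, so the segment $[z_j,w]$ meets $\partial K_j$. Thus $z$ is a limit of points of $\partial K_j$. Now normalise the polynomials vanishing on $\partial K_j$ to have coefficient vectors of length one. A subsequence converges to a nonzero polynomial of degree at most $M$ vanishing on $\partial K$, so $K \in \mathcal{K}_M(n)$.
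\end{proof}

\begin{proof}[Proof of Proposition \ref{p:negligible}]
We use induction on $n$. When $n=1$ the boundary is finite. Let $n \geq 2$ and assume the result in dimension $n-1$. For $z \in K$ define
\begin{equation*}
\ell(z) = \max\{|w| : |w| \leq 1, \ z \pm w \in K\},
\end{equation*}
so that $\ell(z) = 0$ exactly when $z$ is an extreme point of $K$.

\smallskip
\emph{Step 1. A compact set $Z \subset \partial K$ is negligible if $\inf_Z \ell > 0$.}
We compare $K$ repeatedly with cylinders. This follows the idea of Pramanik and Seeger \cite{PS} which is used for the cone in \cite{BD}.

Suppose first that $K \in \mathcal{K}_M(n)$ contains a line. After a rotation, $K = K' \times \mathbb{R}$. If $p$ is a nonzero polynomial vanishing on $\partial K$, then $p(\cdot,t)$ vanishes on $\partial K'$, and is nonzero for some $t$. So $K' \in \mathcal{K}_M(n-1)$. By the induction hypothesis and \eqref{e:cylinder}, compact subsets of $\partial K$ are negligible.

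Put $c = \frac{1}{2}|\frac{1}{n}\mathbb{B}|^\epsilon$. It follows that there is $L > 0$ such that, for all $K \in \mathcal{K}_M(n)$,
\begin{equation} \label{e:long}
\overline{\gamma}(\partial K \cap \mathbb{B}) < c \qquad \text{whenever } z \pm w \in K \text{ for some } z \in \mathbb{B} \text{ and } |w| \geq L.
\end{equation}
Indeed, Lemma \ref{l:compact} applied to a sequence of counterexamples with $L \to \infty$ would give a limit $K$ containing a line. The set $\partial K \cap \mathbb{B}$ would have an open neighbourhood $U$ with $\gamma(U) < c$, contradicting property (1).

Call $(K,B,Z)$ \emph{admissible} if $K \in \mathcal{K}_M(n)$, the set $B$ is compact and convex, $Z \subset B \cap \partial K$ is compact, and for every $z \in Z$ there is a vector $w \notin nL(B-B)$ with $z \pm w \in K$. This notion is affine invariant. Let $\Gamma$ be the least constant such that $\overline{\gamma}(Z) \leq \Gamma |B|^\epsilon$ for all admissible triples. By \eqref{e:trivial}, $\Gamma \leq 1$.

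Take an admissible triple with $Z \neq \emptyset$ and $|B| > 0$. By John's theorem we may assume that $\frac{1}{n}\mathbb{B} \subset B \subset \mathbb{B}$. The vectors $w$ then have length at least $L$, so by \eqref{e:long} some open neighbourhood of $Z$ has a decomposition \eqref{e:decomposition} with constant $c$. Each triple $(K, B \cap B_j, Z \cap B_j)$ is again admissible. Therefore \eqref{e:compose} gives
\begin{equation*}
\overline{\gamma}(Z) \leq c \max_j |B_j|^{-\epsilon} \, \Gamma |B \cap B_j|^\epsilon \leq c\Gamma \leq \tfrac{1}{2}\Gamma|B|^\epsilon.
\end{equation*}
In the remaining cases $\overline{\gamma}(Z) = 0$. Hence $\Gamma \leq \frac{1}{2}\Gamma$, and so $\Gamma = 0$. If $\inf_Z \ell > 0$, then $(K,B,Z \cap B)$ is admissible for every sufficiently small closed ball $B$. Finitely many such balls cover $Z$, which completes this step.

\smallskip
\emph{Step 2. Manifolds of extreme points.}
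Let $Y \subset \partial K$ be a smooth submanifold of dimension $k \geq 1$ consisting of extreme points of $K$. Let $Y^\circ$ be the set of $z \in Y$ for which there are $\nu \in \mathbb{R}^n$ and $a > 0$ such that
\begin{equation} \label{e:definite}
\nu \cdot (y - z) \leq -a|y-z|^2 \qquad \text{for all } y \in Y \text{ near } z.
\end{equation}
We claim that $Y^\circ$ is dense in $Y$, and that each of its points has a negligible compact neighbourhood in $Y$.

Fix $y_0 \in Y$ and a small $r > 0$. The sets $Y_r = \{y \in Y : |y - y_0| \leq r\}$ and $Y_r' = \{y \in Y : |y - y_0| = r\}$ are compact. As $y_0$ is extreme, it does not lie in the convex hull of $Y_r'$. So there is a nonempty open set of vectors $\nu$ for which $\nu \cdot y_0 > \max_{y \in Y_r'} \nu \cdot y$. By Sard's theorem, applied to the map $(y,\nu) \mapsto \nu$ on the normal bundle of $Y$, we may choose such a $\nu$ for which $y \mapsto \nu \cdot y$ has only nondegenerate critical points on $Y$. Its maximum on $Y_r$ is attained at a point outside $Y_r'$, and this point satisfies \eqref{e:definite}. This proves density.

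Now let $z \in Y^\circ$. Then $\nu$ is nonzero and normal to $Y$ at $z$. Choose orthonormal coordinates centred at $z$, with the first $k$ axes tangent to $Y$ and the last in the direction of $-\nu$. Near $z$, the manifold $Y$ consists of the points $(x,g(x),h_0(x))$ with $x \in \mathbb{R}^k$. Here $g$ takes values in $\mathbb{R}^{n-1-k}$ (and is absent if $k = n-1$), both $g$ and $h_0$ vanish together with their gradients at $0$, and $h_0''(0)$ is positive definite. Thus $Y$ lies locally in the graph of
\begin{equation*}
h(x,x') = h_0(x) + |x' - g(x)|^2.
\end{equation*}
The Hessian of $h$ at the origin is positive definite, so the claim follows from \eqref{e:curved}.

\smallskip
\emph{Step 3. Stratification.}
If $K$ has empty interior, it lies in a hyperplane and there is nothing to prove. Otherwise, let $p$ be a nonzero polynomial vanishing on $\partial K$. Each of the finitely many components of $\{p \neq 0\}$ lies either inside or outside $K$, and $K$ is the closure of the union of those inside. So $K$ is semialgebraic, and hence so is $\ell$. It suffices to show that every compact semialgebraic set $Z \subset \partial K$ is negligible. We do so by induction on $k = \dim Z$, the case of finite sets being clear.

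We use the following standard facts, for which see \cite[Chapters 2 and 9]{BCR}. The set $Z$ can be partitioned into finitely many smooth semialgebraic submanifolds $Y$, on each of which $\ell$ is either identically zero, or continuous and positive. For a nonempty semialgebraic set $Y$ one has $\dim \overline{Y} = \dim Y$ and $\dim (\overline{Y} \setminus Y) < \dim Y$. A semialgebraic subset of a $k$-dimensional stratum has dimension less than $k$ if its relative interior is empty.

Let $k \geq 1$. If $Y$ is a $k$-dimensional stratum on which $\ell = 0$, then $Y^\circ$ is semialgebraic by the Tarski--Seidenberg theorem, and dense in $Y$ by Step 2. So $\dim(Y \setminus Y^\circ) < k$. Let $Z'$ be the closure of the union of these sets $Y \setminus Y^\circ$, the strata of dimension less than $k$, and the sets $\overline{Y} \setminus Y$ for all strata $Y$. Then $Z' \subset Z$ is compact and semialgebraic with $\dim Z' < k$, so it is negligible. Near any point of $Z \setminus Z'$, the set $Z$ coincides with a single $k$-dimensional stratum. By Step 1 or Step 2, that point has a negligible compact neighbourhood in $Z$.

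Given $\eta > 0$, choose an open set $U' \supset Z'$ with $\gamma(U') < \eta$. The compact set $Z \setminus U'$ is covered by finitely many negligible sets, so it lies in an open set $U''$ with $\gamma(U'') < \eta$. By \eqref{e:union}, $\overline{\gamma}(Z) \leq 2\eta$. Hence $Z$ is negligible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:bernstein}]
Write $s = 1 - \frac{2}{q} = \frac{2}{N+1}$, $\omega = |\frac{1}{2N}\mathbb{B}|$ and $c = (\omega/2)^\epsilon$. There is $0 < \delta \leq \frac{1}{2}$ such that, for every $K \in \mathcal{K}_M(N)$, the $\delta$-neighbourhood of $\partial K \cap \mathbb{B}$ has a decomposition with constant $c$. Otherwise, we could apply Lemma \ref{l:compact} to a sequence of counterexamples with $\delta \to 0$, and Proposition \ref{p:negligible} for the limit would contradict property (1).

We prove \eqref{e:bernstein} with $C = \delta^{-Ns}$, by induction on the least integer $k \geq 0$ such that $|B| \leq 2^k \delta^{-N} V$. If $k=0$, the Hausdorff--Young and H\"older inequalities give
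\begin{equation*}
\|u\|_{L^q}^2 \leq |B|^s \|u\|_{L^2}^2 \leq C|B|^\epsilon V^{s-\epsilon} \|u\|_{L^2}^2.
\end{equation*}

Let $k \geq 1$. The statement is invariant under affine changes of the frequency variable, with $V$ scaling as a volume. So we may assume that $\frac{1}{2N}\mathbb{B} \subset B \subset \frac{1}{2}\mathbb{B}$, and then $|B| \geq \omega$ and $V < \delta^N |\mathbb{B}|$. A point $z \in K$ at distance at least $\delta$ from $\partial K$ has $v_K(z) \geq \delta^N|\mathbb{B}|$. It follows that $\widehat{u}$ vanishes outside the $\delta$-neighbourhood of $\partial K \cap \mathbb{B}$, and so \eqref{e:decomposition} applies to $u$.

We may discard the sets $A_j$ of measure zero. For the others, testing \eqref{e:decomposition} on a nonzero element of $\mathcal{F}(A_j)$ gives $c|B_j|^{-\epsilon} \geq 1$, that is, $|B_j| \leq \omega/2 \leq |B|/2$. The induction hypothesis therefore applies to $P_{A_j}u$, with $B_j$ in place of $B$. By Plancherel's theorem,
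\begin{equation*}
\|u\|_{L^q}^2 \leq c \sum_j |B_j|^{-\epsilon} \, C|B_j|^\epsilon V^{s-\epsilon} \|P_{A_j}u\|_{L^2}^2 = cC V^{s-\epsilon}\|u\|_{L^2}^2.
\end{equation*}
Since $c \leq |B|^\epsilon$, this closes the induction.
\end{proof}

\begin{remark}
Convexity enters Proposition \ref{p:negligible} through the alternative in Steps 1 and 2. At a generic point, a stratum of $\partial K$ either lies in a positively curved hypersurface, or is covered by segments along which $K$ looks like a cylinder. A saddle has neither property, and the argument does not extend to hypersurfaces whose principal curvatures have different signs.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BCR} J. Bochnak, M. Coste, M.-F. Roy, \textit{Real algebraic geometry}, Springer, Berlin, 1998.

\bibitem{BD} J. Bourgain, C. Demeter, \textit{The proof of the $l^2$ decoupling conjecture}, Ann. of Math., \textbf{182} (2015), 351--389.

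\bibitem{CKZ} A. Carbery, C. Kenig, S. Ziesler, \textit{Restriction for flat surfaces of revolution in $\mathbb{R}^3$}, Proc. Amer. Math. Soc., \textbf{135} (2007), 1905--1914.

\bibitem{CZ} A. Carbery, S. Ziesler, \textit{Restriction and decay for flat hypersurfaces}, Publ. Mat., \textbf{46} (2002), 405--434.

\bibitem{CDMM} M. Cowling, S. Disney, G. Mauceri, D. M\"uller, \textit{Damping oscillatory integrals}, Invent. Math., \textbf{101} (1990), 237--260.

\bibitem{GMO} L. Guth, D. Maldague, C. Oh, \textit{$l^2$ decoupling theorem for surfaces in $\mathbb{R}^3$}, preprint.

\bibitem{LeeOh} S. Lee, S. Oh, \textit{Damping oscillatory integrals of convex analytic functions}, preprint.

\bibitem{Li} J. Li, \textit{Affine restriction estimates for surfaces in $\mathbb{R}^3$ via decoupling}, preprint.

\bibitem{LiYang} J. Li, T. Yang, \textit{Decoupling for smooth surfaces in $\mathbb{R}^3$}, preprint.

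\bibitem{Macbeath} A. M. Macbeath, \textit{A theorem on non-homogeneous lattices}, Ann. of Math., \textbf{56} (1952), 269--293.

\bibitem{Oberlin} D. M. Oberlin, \textit{A uniform Fourier restriction theorem for surfaces in $\mathbb{R}^d$}, Proc. Amer. Math. Soc., \textbf{140} (2012), 263--265.

\bibitem{PS} M. Pramanik, A. Seeger, \textit{$L^p$ regularity of averages over curves and bounds for associated maximal operators}, Amer. J. Math., \textbf{129} (2007), 61--103.

\bibitem{Sjolin} P. Sj\"olin, \textit{Fourier multipliers and estimates of the Fourier transform of measures carried by smooth curves in $\mathbb{R}^2$}, Studia Math., \textbf{51} (1974), 169--182.

\bibitem{SoggeStein} C. D. Sogge, E. M. Stein, \textit{Averages of functions over hypersurfaces in $\mathbb{R}^n$}, Invent. Math., \textbf{82} (1985), 543--556.

\bibitem{Stein} E. M. Stein, \textit{Harmonic analysis: real-variable methods, orthogonality, and oscillatory integrals}, Princeton University Press, 1993.

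\bibitem{Tomas} P. A. Tomas, \textit{A restriction theorem for the Fourier transform}, Bull. Amer. Math. Soc., \textbf{81} (1975), 477--478.

\end{thebibliography}
\end{document}
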